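\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[linesnumbered,ruled,vlined]{algorithm2e}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Diag}{\operatorname{Diag}}
\newcommand{\one}{\boldsymbol{1}}
\newcommand{\bA}{\boldsymbol{A}}
\newcommand{\bB}{\boldsymbol{B}}
\newcommand{\bH}{\boldsymbol{H}}
\newcommand{\bI}{\boldsymbol{I}}
\newcommand{\bL}{\boldsymbol{L}}
\newcommand{\bM}{\boldsymbol{M}}
\newcommand{\bT}{\boldsymbol{T}}
\newcommand{\bW}{\boldsymbol{W}}
\newcommand{\bb}{\boldsymbol{b}}
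\newcommand{\bc}{\boldsymbol{c}}
\newcommand{\bg}{\boldsymbol{g}}
\newcommand{\bh}{\boldsymbol{h}}
\newcommand{\br}{\boldsymbol{r}}
\newcommand{\bu}{\boldsymbol{u}}
\newcommand{\bv}{\boldsymbol{v}}
\newcommand{\bw}{\boldsymbol{w}}
\newcommand{\bx}{\boldsymbol{x}}
\newcommand{\by}{\boldsymbol{y}}
\newcommand{\bz}{\boldsymbol{z}}
\newcommand{\bxi}{\boldsymbol{\xi}}
\newcommand{\tbh}{\widetilde{\boldsymbol{h}}}
\newcommand{\tbv}{\widetilde{\boldsymbol{v}}}
\newcommand{\tbxi}{\widetilde{\boldsymbol{\xi}}}
\newcommand{\xs}[1]{\boldsymbol{x}^*_{#1}}

\title{The $p\to q$ Norm of a Non-Negative Matrix\\ to High Accuracy in Nearly-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that for all $p\ge q\ge 1$, the $p\to q$ norm of a non-negative matrix with $s$ non-zero entries can be computed to relative error $\eps$ in time $\Ot(s\log(1/\eps))$. The bound depends neither on $p$ and $q$ nor on the entries. It improves on both $\Ot(s^{3/2}\log(1/\eps))$ (Pirazzini and Spielman, 2026) and $\Ot(s/\eps)$ (Objois and Vladu, 2026).

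The algorithm is an interior point method that takes only $O(\log s\cdot\log(s/\eps))$ steps, each consisting of two Laplacian solves to inverse-polynomial accuracy. Long steps are possible because every coordinate of its central path is a log-convex function of the path parameter.

The same running time holds for norms of non-negative tensors and for the spectral radius of uniform hypergraphs.
\end{abstract}

\section{Introduction}

For a matrix $\bA\in\R^{m\times n}$ and exponents $p,q\in[1,\infty]$, let
\[
 \norm{\bA}_{p\to q}=\max_{\norm{\bu}_p=1}\norm{\bA\bu}_q .
\]
This generalizes the largest singular value, and for most exponents it is NP-hard to compute \cite{Ste05,BV11}. The main tractable case is that of a non-negative matrix with $p\ge q$, which arises in robust optimization \cite{Ste05} and oblivious routing \cite{ER09,BV11}.

Two incomparable algorithms have been the fastest for this case. For a matrix with $s$ non-zero entries, Objois and Vladu \cite{OV26} reach relative error $\eps$ in time $\Ot(s/\eps)$. Pirazzini and Spielman \cite{PS26} give an interior point method (IPM) that runs in time $\Ot(s^{3/2}\log(1/\eps))$. We obtain the better dependence on both parameters at once.

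\begin{theorem}\label{thm:main}
Let $\bA$ be a non-negative matrix with $s\ge2$ non-zero entries, let $1\le q\le p\le\infty$, and let $0<\eps\le 1/2$. In expected time $\Ot(s\log\frac1\eps)$ one can compute a vector $\bu$ with $\norm{\bu}_p=1$ and a number $\lambda$ such that
\[
 (1-\eps)\lambda\le\norm{\bA\bu}_q\le\norm{\bA}_{p\to q}\le\lambda .
\]
The algorithm performs $O(\log s\cdot\log\frac s\eps)$ iterations. Each uses $O(s)$ operations and solves two Laplacian systems of size $O(s)$ to accuracy $s^{-O(1)}$. All hidden constants are independent of $p$, $q$ and $\bA$.
\end{theorem}

The output is always correct, and randomness is used only inside the Laplacian solver. Outside the solver an iteration has parallel depth $O(\log s)$, so the algorithm can take full advantage of parallel solvers such as \cite{SZ23}. Within the same time bound it also finds a certificate for the upper bound $\lambda$ that can be checked in linear time (Proposition~\ref{prop:certificate}).

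Table~\ref{tab:comparison} lists earlier running times. Its last two earlier entries show that fast convergence was already known when $p=q=2$ and when $p/q$ is bounded away from $1$. For $p=q\notin\{1,2,\infty\}$ and, say, $\eps=1/s$, the best bound we know of was $\Ot(s^{3/2})$.

\begin{table}[ht]
\centering
\caption{Running times for non-negative matrices with $m=O(n)$. The symbol $\kappa$ stands for a condition number that depends on the input.}
\label{tab:comparison}
\medskip
\begin{tabular}{lll}
\toprule
Algorithm & Exponents & Running time\\
\midrule
Cutting planes \cite{Ste05,JLSW20} & $p\ge q$ & $\Ot((ns+n^3)\log\frac1\eps)$\\[2pt]
Objois and Vladu \cite{OV26} & $p\ge q$ & $\Ot(s/\eps)$\\[2pt]
Pirazzini and Spielman \cite{PS26} & $p\ge q$ & $\Ot(s^{3/2}\log\frac1\eps)$\\[2pt]
Shift-and-invert \cite{AJSS19} & $p=q=2$ & $\Ot(s\log^{O(1)}\frac\kappa\eps)$\\[2pt]
Power method \cite{Boy74,GTH19} & $p>q$ & $\Ot(\frac{p-1}{p-q}\,s\log\frac\kappa\eps)$\\[2pt]
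This work & $p\ge q$ & $\Ot(s\log\frac1\eps)$\\
\bottomrule
\end{tabular}
\end{table}

The algorithm is not specific to matrices.

\begin{theorem}\label{thm:tensor}
Let $P(\bu_1,\dots,\bu_J)$ be a polynomial with non-negative coefficients that is homogeneous of degree $d_\ell\ge1$ in the vector $\bu_\ell$ for each $\ell$. Let $s$ be the total number of occurrences of variables in its monomials. Suppose that $p_1,\dots,p_J\in[1,\infty]$ satisfy $\sum_\ell d_\ell/p_\ell\le1$, and let $\norm{P}$ be the maximum of $P$ subject to $\norm{\bu_\ell}_{p_\ell}=1$ for all $\ell$. Then, with the iteration count and running time of Theorem~\ref{thm:main}, one can compute a feasible point and a number $\lambda$ with
\[
 (1-\eps)\lambda\le P(\bu_1,\dots,\bu_J)\le\norm{P}\le\lambda .
\]
\end{theorem}

When all $d_\ell=1$, this computes the norm of a non-negative tensor. When $J=1$ and $p_1=d_1$, it computes the spectral radius of a weighted uniform hypergraph. No irreducibility assumption is needed.

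In Section~\ref{sec:limits} we examine how much room is left in Theorem~\ref{thm:main}. A better dependence on $\eps$ would yield a corresponding improvement for Laplacian solvers, and the problem becomes NP-hard if the hypothesis $p\ge q$ is dropped.

\subsection{Techniques and proof overview}

We first rewrite the problem as the maximization of a single function $f$ over a simplex of dimension $N\le m+n+1$. The function $f$ is a positive combination of weighted geometric means, and its maximum $\rho$ is the norm (Section~\ref{sec:formulation}). For $\lambda>\rho$ we consider the minimizer $\xs{\lambda}$ of
\[
 \lambda\sum_i\bx(i)-f(\bx)-\sum_i\log\bx(i),
\]
and follow it as $\lambda$ decreases to $\rho$. The scaled Hessian of this function is exactly the identity plus a graph Laplacian. The observation that Newton systems for this problem have Laplacian structure is due to \cite{PS26}. Their barrier is different: it has a variable for each non-zero entry, and is analyzed through self-concordance, which is the source of their $\sqrt s$ iterations. We measure distances by the $\ell_\infty$ norm of $\log\bx$ instead. Three ingredients make this work.

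First, the path is short in this metric (Theorem~\ref{thm:stability}). A standard argument shows that halving $\lambda-\rho$ multiplies each coordinate of $\xs{\lambda}$ by at most $2N$. The optimality conditions are also convex in $\log\bx$, which makes each $\log\xs{\lambda}(i)$ convex in $\lambda$. So the factor $2N$ cannot be gained abruptly, and $\lambda-\rho$ can shrink by a factor $1-\Omega(1/\log N)$ while every coordinate changes by a constant factor.

Second, Newton's method works in an $\ell_\infty$ neighborhood of constant radius (Lemma~\ref{lem:sandwich}). We apply a Newton direction $\bh$ by multiplying $\bx$ by $e^{\bh}$. Convexity in $\log\bx$ then keeps the iterates below the path. Concavity in $\bx$ shows that the path lies below a point close to $\bx\circ(\one+\frac54\bh)$. The path is trapped between these two points.

Third, we control solver errors in a way that does not depend on $\eps$ (Lemma~\ref{lem:newton}). The Hessian can have condition number $1/\eps$ or more, so making the residual small in every coordinate would cost a second factor of $\log(1/\eps)$. We keep the error in the dual Hessian norm, and use the fact that the Hessian norm is submultiplicative under entrywise products, up to a factor of $2$.

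\subsection{Related work}

Boyd \cite{Boy74} introduced a non-linear power method for this problem, and Bhaskara and Vijayaraghavan \cite{BV11} bounded its number of iterations by a polynomial in the dimension and $1/\eps$. For $p>q$ it contracts Hilbert's projective metric by the factor $(q-1)/(p-1)$ \cite{GTH19,GHT20}. This gives no contraction at $p=q$. The change of variables that makes the problem concave is due to Steinberg \cite{Ste05}. For tensors and hypergraphs, Friedland and Gaubert \cite{FG23} obtain polynomial-time algorithms in the Turing model from the convexity in $\log\bx$ that we also use, an idea that goes back to Kingman \cite{Kin61}. Newton-type iterations with local quadratic convergence are also known; see \cite{XBL25}.

The work closest to ours in method concerns M-matrices. Ahmadinejad, Jambulapati, Saberi and Sidford \cite{AJSS19} compute Perron vectors by gradually lowering a shift, the role played here by $\lambda$. Vladu \cite{Vla25} showed that IPMs for M-matrices can beat the square-root iteration bound. Liu, Sidford and Tu \cite{LST26} then gave an $\ell_\infty$ path-following method with polylogarithmically many iterations for scaling a symmetric M-matrix. When $p=q=2$, finding one point of our path is an instance of their problem. Their analysis relies on the objective being quadratic, so that the residual after a Newton step is the entrywise square of the step. That identity is not available for general exponents, and we use two-sided comparisons in its place.

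Multiplicative Newton updates appear in Permenter's log-domain IPMs \cite{Per20}. The one-sided behavior of Newton's method on convex monotone systems is classical \cite{OR70,EKL10}. The bound of $2N$ above adapts the near-monotonicity of the central path of a linear program \cite{VY96}.

\section{Preliminaries}

\subsection{Notation}

Vectors and matrices are written in boldface, and $\bx(i)$ is a coordinate of $\bx$. We write $\bx\circ\by$ for the entrywise product. Quotients, scalar powers, exponentials, logarithms and inequalities of vectors are entrywise too, and a scalar compared with a vector is compared with each entry. The dual exponent $p^*$ satisfies $1/p+1/p^*=1$. For $\bM\succ0$ we set $\norm{\bv}_{\bM}=\sqrt{\bv^\top\bM\bv}$. Its dual norm is $\norm{\cdot}_{\bM^{-1}}$.

Logarithms are natural. The notation $\Ot$ hides powers of $\log s$, but nothing that depends on $\eps$. We count operations on real numbers, including $\exp$ and $\log$, at unit cost.

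\subsection{Laplacian solvers}

A \emph{grounded Laplacian} is the Laplacian of a connected graph with positive edge weights, with the row and column of one vertex deleted. It is positive definite and diagonally dominant. We say that $\tbv$ solves $\bM\bv=\bc$ \emph{to accuracy $\delta$} if
\[
 \norm{\tbv-\bM^{-1}\bc}_{\bM}\le\delta\norm{\bM^{-1}\bc}_{\bM}.
\]

\begin{theorem}[\cite{ST04,KOSZ13,KS16}]\label{thm:solver}
Given a grounded Laplacian $\bM$ with $s$ non-zero entries, a vector $\bc$, and $0<\delta\le1/2$, one can compute in expected time $\Ot(s\log\frac1\delta)$ a vector that, with probability at least $1/2$, solves $\bM\bv=\bc$ to accuracy $\delta$.
\end{theorem}

We may assume that the solver never fails, by the following standard use of tree preconditioners. Let the graph have edge set $E$ and vertex set $V$, let $C=\sqrt{|E||V|}$, and let $\bT$ be the grounded Laplacian of a maximum-weight spanning tree. Each edge is spanned by a tree path of fewer than $|V|$ edges that are at least as heavy, so $\bT\preceq\bM\preceq C^2\bT$. Run the solver with accuracy $\delta/C^2$ until
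\[
 \norm{\bc-\bM\tbv}_{\bT^{-1}}\le(\delta/C)\norm{\bc}_{\bT^{-1}} .
\]
This test takes linear time. Every successful run passes it, and every vector that passes it has accuracy $\delta$.

\section{A homogeneous formulation of the problem}\label{sec:formulation}

A \emph{degree-one posynomial} is a function on $\R^N_{\ge0}$ of the form
\[
 f(\bx)=\sum_{k=1}^K\phi_k(\bx),\qquad \phi_k(\bx)=a_k\prod_{i=1}^N\bx(i)^{\bw_k(i)},
\]
where each $a_k>0$ and each $\bw_k$ is a probability vector. Its \emph{size} is the total number of non-zero entries of the $\bw_k$. We discard variables that do not occur, so $N$ is at most the size. Our goal is to approximate
\[
 \rho=\max\{f(\bx):\bx\ge0,\ \norm{\bx}_1=1\}=\sup_{\bx>0}\frac{f(\bx)}{\norm{\bx}_1}.
\]

\begin{lemma}\label{lem:reduction}
Let $P\ne0$ be as in Theorem~\ref{thm:tensor}. In time $O(s)$ one can construct a degree-one posynomial $f$ of size at most $2s$ with $\rho=\norm{P}$. From any $\bx>0$ one can compute in time $O(s)$ a feasible point with $P(\bu_1,\dots,\bu_J)\ge f(\bx)/\norm{\bx}_1$.
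\end{lemma}

\begin{proof}
As the coefficients are non-negative, $P$ has a non-negative maximizer in which $\bu_\ell=\one$ whenever $p_\ell=\infty$. Substitute these blocks, and let $\ell$ range over the others. Set $\alpha_\ell=d_\ell/p_\ell$ and $\alpha_0=1-\sum_\ell\alpha_\ell\ge0$. For a scalar $x_0$ and vectors $\bx_\ell$, define
\[
 f(\bx)=(x_0/\alpha_0)^{\alpha_0}\;P\bigl((\bx_1/\alpha_1)^{1/p_1},(\bx_2/\alpha_2)^{1/p_2},\dots\bigr),
\]
omitting $x_0$ and its factor if $\alpha_0=0$. The exponents in every term sum to $1$. Given $\bx>0$, put $X_0=x_0$, $X_\ell=\norm{\bx_\ell}_1$ and $\bu_\ell=(\bx_\ell/X_\ell)^{1/p_\ell}$. This point is feasible. By homogeneity and the weighted AM--GM inequality,
\[
 f(\bx)=P(\bu_1,\dots,\bu_J)\prod_{\ell\ge0}(X_\ell/\alpha_\ell)^{\alpha_\ell}\le P(\bu_1,\dots,\bu_J)\,\norm{\bx}_1 .
\]
So $\rho\le\norm{P}$. Conversely, given a non-negative maximizer of $P$, the choice $x_0=\alpha_0$ and $\bx_\ell=\alpha_\ell\bu_\ell^{p_\ell}$ has $\norm{\bx}_1=1$ and $f(\bx)=\norm{P}$.
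\end{proof}

For a matrix we take $P(\bv,\bu)=\bv^\top\bA\bu$ with exponents $q^*$ and $p$. The condition $1/q^*+1/p\le1$ is the same as $p\ge q$, and up to a constant factor
\[
 f(\bz,\by,t)=\sum_{i,j}\bA(i,j)\,\bz(i)^{1/q^*}\by(j)^{1/p}\,t^{1/q-1/p}.
\]
From here through Section~\ref{sec:newton}, $f$ is an arbitrary degree-one posynomial of size $O(s)$.

For $\bx>0$, define
\[
 \bg(\bx)=\bx\circ\nabla f(\bx)=\sum_k\phi_k(\bx)\bw_k .
\]
Note that $\ip{\one}{\bg(\bx)}=f(\bx)$. For $\by\ge0$, the AM--GM inequality gives
\begin{equation}\label{eq:amgm}
 \phi_k(\by)\le\phi_k(\bx)\ip{\bw_k}{\by/\bx}.
\end{equation}
Summing over $k$, we obtain
\begin{equation}\label{eq:dual}
 f(\by)\le\ip{\nabla f(\bx)}{\by},\qquad\text{and hence}\qquad\rho\le\norm{\nabla f(\bx)}_\infty .
\end{equation}

Our barrier objective is
\[
 \Phi_\lambda(\bx)=\lambda\ip{\one}{\bx}-f(\bx)-\sum_i\log\bx(i).
\]
We work with its scaled negative gradient, which we call the \emph{residual}, and its scaled Hessian:
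\begin{align*}
 \br_\lambda(\bx)&=-\bx\circ\nabla\Phi_\lambda(\bx)=\bg(\bx)+\one-\lambda\bx,\\
 \bH(\bx)&=\Diag(\bx)\,\nabla^2\Phi_\lambda(\bx)\,\Diag(\bx)=\bI+\bL(\bx).
\end{align*}
Here
\[
 \bL(\bx)=\Diag(\bg(\bx))-\bW(\bx),\qquad\bW(\bx)=\sum_k\phi_k(\bx)\bw_k\bw_k^\top .
\]
Since $\bW\ge0$ and $\bW\one=\bg$, the matrix $\bL$ is the Laplacian of a graph with edge weights $\bW(i,j)$. Thus
\begin{equation}\label{eq:energy}
 \norm{\bv}_{\bH}^2=\sum_i\bv(i)^2+\sum_{i<j}\bW(i,j)\bigl(\bv(i)-\bv(j)\bigr)^2 .
\end{equation}

\begin{lemma}\label{lem:hessian}
Let $\bx>0$ and $\bH=\bH(\bx)$. Then $\bH\one=\one$ and $\bI\preceq\bH\preceq(1+f(\bx))\bI$. In particular $\norm{\bv}_\infty\le\norm{\bv}_{\bH}$. Moreover, for all vectors $\bv$ and $\by$:
\begin{enumerate}
\item[(a)] If $\bH\bv\ge0$, then $\bv\ge0$ and $\norm{\bv}_{\bH}\le\sqrt N\norm{\bv}_\infty$.
\item[(b)] $\norm{\bv\circ\by}_{\bH}\le2\norm{\bv}_{\bH}\norm{\by}_{\bH}$.
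\item[(c)] If $\norm{\bv}_\infty\le c$, then $\bH\preceq e^c\bH(\bx\circ e^{\bv})$ and $\norm{e^{\bv}}_{\bH}^2\le e^{2c}(N+\norm{\bv}_{\bH}^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first claims follow from $\bL\one=0$ and $0\preceq\bL\preceq\Diag(\bg)\preceq f(\bx)\bI$.

(a) If $i$ minimizes $\bv(i)$, then $(\bL\bv)(i)\le0$, so $\bv(i)\ge(\bH\bv)(i)\ge0$. Also,
\[
 \bv^\top\bH\bv\le\norm{\bv}_\infty\ip{\one}{\bH\bv}=\norm{\bv}_\infty\ip{\one}{\bv}\le N\norm{\bv}_\infty^2 .
\]

(b) Write $\bv(i)\by(i)-\bv(j)\by(j)=\bv(i)(\by(i)-\by(j))+\by(j)(\bv(i)-\bv(j))$. By \eqref{eq:energy} and the triangle inequality, $\norm{\bv\circ\by}_{\bH}\le\norm{\bv}_\infty\norm{\by}_{\bH}+\norm{\by}_\infty\norm{\bv}_{\bH}$.

(c) Both claims follow from \eqref{eq:energy}. For the first, $\phi_k(\bx\circ e^{\bv})=\phi_k(\bx)e^{\ip{\bw_k}{\bv}}\ge e^{-c}\phi_k(\bx)$. For the second, $e^{\bv(i)}\le e^c$ and $|e^{\bv(i)}-e^{\bv(j)}|\le e^c|\bv(i)-\bv(j)|$.
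\end{proof}

The next lemma bounds the residual from both sides in terms of the same linear map. It takes the place of self-concordance in our analysis.

\begin{lemma}\label{lem:twosided}
Let $\bx>0$ and $\lambda\in\R$, and write $\br=\br_\lambda(\bx)$ and $\bH=\bH(\bx)$. Then
\begin{align}
 \br_\lambda(\bx\circ e^{\bv})&\ge e^{\bv}\circ(\br-\bH\bv)&&\text{for all }\bv,\label{eq:lower}\\
 \br_\lambda(\bx\circ(\one+\bv))&\le(\one+\bv)\circ\br-\bH\bv&&\text{for all }\bv>-1.\label{eq:upper}
\end{align}
\end{lemma}

\begin{proof}
Evaluate $\bg$, $\bW$, $\bL$ and $\phi_k$ at $\bx$ unless stated otherwise. Using $e^t\ge1+t$,
\begin{align}
 e^{-\bv(i)}\bigl(\bg(\bx\circ e^{\bv})(i)+1\bigr)
 &=\sum_k\phi_k\bw_k(i)\,e^{\ip{\bw_k}{\bv}-\bv(i)}+e^{-\bv(i)}\label{eq:convex}\\
 &\ge\bg(i)+(\bW\bv)(i)-\bg(i)\bv(i)+1-\bv(i)=\bg(i)+1-(\bH\bv)(i).\nonumber
\end{align}
Subtracting $\lambda\bx(i)$ and multiplying by $e^{\bv(i)}$ gives \eqref{eq:lower}. Next, \eqref{eq:amgm} gives
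\[
 \bg(\bx\circ(\one+\bv))\le\bg+\bW\bv=(\one+\bv)\circ\bg-\bL\bv .
\]
Adding $\one-\lambda\bx\circ(\one+\bv)=(\one+\bv)\circ(\one-\lambda\bx)-\bv$ to both sides gives \eqref{eq:upper}.
\end{proof}

\section{A long-step interior point method}\label{sec:ipm}

Algorithm~\ref{alg:ipm} is the complete method. It calls a routine $\textsc{HSolve}(\bx,\bc,\delta)$ that solves $\bH(\bx)\bv=\bc$ to accuracy $\delta$; we implement this routine in Lemma~\ref{lem:hsolve}. The first solve in an iteration estimates how fast the central path is moving, and the second is a Newton step. Throughout, we fix
\[
 \eta=10^{-3}N^{-1/2},\qquad\delta=\eta/N .
\]

\begin{algorithm}[ht]
\caption{\textsc{LongStepIPM}}\label{alg:ipm}
\SetKwInOut{Input}{Input}
\SetKwInOut{Output}{Output}
\Input{A degree-one posynomial $f$ in $N$ variables, and $0<\eps\le1/2$.}
\Output{$\bx>0$ and $\lambda$ with $(1-\eps)\lambda\le f(\bx)/\norm{\bx}_1\le\rho<\lambda$.}
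$\lambda\gets25f(\one)$ and $\bx\gets\one/\lambda$\;
\While{$f(\bx)<(1-\eps)\lambda\norm{\bx}_1$}{
 $\tbxi\gets\textsc{HSolve}(\bx,\bx,\delta)$\;
 $\lambda\gets\lambda-1/(10\norm{\tbxi}_\infty)$\;
 $\tbh\gets\textsc{HSolve}(\bx,\br_\lambda(\bx),\delta)$\;
 $\bx\gets\bx\circ e^{\tbh}$\;
}
\Return{$(\bx,\lambda)$}
\end{algorithm}

\begin{theorem}\label{thm:ipm}
Algorithm~\ref{alg:ipm} meets its output guarantee and performs at most
\[
 \bigl\lceil50\log(2N)\log(100N^2/\eps)\bigr\rceil
\]
iterations.
\end{theorem}

This section treats the central path and the two ends of the algorithm. Section~\ref{sec:newton} analyzes an iteration and completes the proof.

\subsection{The central path}

Let $\lambda>\rho$. The function $\Phi_\lambda$ is strictly convex because $\bH\succ0$, and it is at least $\sum_i((\lambda-\rho)\bx(i)-\log\bx(i))$. So it has a unique minimizer $\xs{\lambda}>0$, which is the unique zero of $\br_\lambda$. The residual at any other point tells us where this minimizer lies.

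\begin{lemma}\label{lem:comparison}
Let $\bx>0$ and $\lambda\in\R$.
\begin{enumerate}
\item[(a)] If $\br_\lambda(\bx)\le0$, then $\rho\le\lambda-1/\norm{\bx}_\infty$ and $\xs{\lambda}\le\bx$.
\item[(b)] If $\lambda>\rho$, then $\bH(\bx)^{-1}\br_\lambda(\bx)\le\log(\xs{\lambda}/\bx)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The hypothesis says that $\nabla f(\bx)\le\lambda\one-\one/\bx$, so the first claim follows from \eqref{eq:dual}. In particular $\xs{\lambda}$ exists. Apply \eqref{eq:lower} at the point $\xs{\lambda}$ with $\bv=\log(\bx/\xs{\lambda})$. This gives $0\ge\br_\lambda(\bx)\ge-e^{\bv}\circ\bH(\xs{\lambda})\bv$, so $\bv\ge0$ by Lemma~\ref{lem:hessian}(a).

(b) Apply \eqref{eq:lower} at $\bx$ with $\bv=\log(\xs{\lambda}/\bx)$. The left side is zero, so $\bH(\bx)\bv\ge\br_\lambda(\bx)$. Now use Lemma~\ref{lem:hessian}(a).
\end{proof}

\begin{theorem}\label{thm:stability}
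Let $\lambda>\rho$ and $0\le t\le1/2$, and set $\lambda'=\lambda-t(\lambda-\rho)$. Then
\[
 \xs{\lambda'}\le(2N)^{2t}\,\xs{\lambda}.
\]
\end{theorem}

\begin{proof}
Let $\mu=(\lambda+\rho)/2$. Summing the coordinates of $\br_\mu(\xs{\mu})=0$ gives
\[
 N=\mu\norm{\xs{\mu}}_1-f(\xs{\mu})\ge(\mu-\rho)\norm{\xs{\mu}}_1=(\lambda-\mu)\norm{\xs{\mu}}_1 .
\]
Since $\one/\xs{\lambda}=\lambda\one-\nabla f(\xs{\lambda})$, inequality \eqref{eq:dual} yields
\[
 \sum_i\frac{\xs{\mu}(i)}{\xs{\lambda}(i)}\le\lambda\norm{\xs{\mu}}_1-f(\xs{\mu})=N+(\lambda-\mu)\norm{\xs{\mu}}_1\le2N .
\]
Hence $\xs{\mu}\le2N\xs{\lambda}$.

By \eqref{eq:convex}, the quantity $(\bg(\bx)(i)+1)/\bx(i)$ is a positive combination of exponentials of linear functions of $\log\bx$. It is therefore convex in $\log\bx$. It equals $\lambda$ at $\xs{\lambda}$ and $\mu$ at $\xs{\mu}$. So at the point
\[
 \by=(\xs{\lambda})^{1-2t}\circ(\xs{\mu})^{2t}
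\]
it is at most $(1-2t)\lambda+2t\mu=\lambda'$. That is, $\br_{\lambda'}(\by)\le0$. By Lemma~\ref{lem:comparison}(a), $\xs{\lambda'}\le\by\le(2N)^{2t}\xs{\lambda}$.
\end{proof}

\subsection{Initialization}

With exact solves, the residual would stay non-negative throughout the algorithm. Our invariant relaxes this by an error that is small in the dual Hessian norm.

\begin{definition}
A pair $(\bx,\lambda)$ with $\bx>0$ is \emph{subcentral} if there is a vector $\bb$ with
\[
 \bb\le\br_\lambda(\bx)\qquad\text{and}\qquad\norm{\bb}_{\bH(\bx)^{-1}}\le\eta .
\]
It is \emph{centered} if, in addition, $\lambda>\rho$ and $\xs{\lambda}\le e^{1/20}\bx$.
\end{definition}

\begin{lemma}\label{lem:init}
The initial pair of Algorithm~\ref{alg:ipm} is centered, and satisfies $\lambda\le25N\rho$.
\end{lemma}

\begin{proof}
We have $\br_\lambda(\bx)=\bg(\bx)\ge0$, so we can take $\bb=0$. Also $\bg(\bx)\le f(\bx)=1/25$. As $\bg$ is homogeneous of degree one,
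\[
 \br_\lambda(e^{1/20}\bx)=\one-e^{1/20}(\one-\bg(\bx))\le1-1.05\cdot0.96<0 .
\]
Lemma~\ref{lem:comparison}(a) now shows that the pair is centered. Finally, $\rho\ge f(\one)/N$.
\end{proof}

\begin{lemma}\label{lem:direction}
Let $(\bx,\lambda)$ be subcentral, and let $\bH=\bH(\bx)$ and $\bh=\bH^{-1}\br_\lambda(\bx)$. Then $\bh\ge-\eta$. If $\bh\le1/6$, then $\norm{\bh}_{\bH}\le\sqrt N/5$. If the pair is centered, then $\bh\le1/20$.
\end{lemma}

\begin{proof}
Let $\bh_0=\bH^{-1}(\br_\lambda(\bx)-\bb)$. Then $\bH\bh_0\ge0$ and $\norm{\bh-\bh_0}_\infty\le\norm{\bh-\bh_0}_{\bH}=\norm{\bb}_{\bH^{-1}}\le\eta$. Lemma~\ref{lem:hessian}(a) gives $\bh_0\ge0$, so $\bh\ge-\eta$. When $\bh\le1/6$ it also gives
\[
 \norm{\bh}_{\bH}\le\sqrt N(1/6+\eta)+\eta\le\sqrt N/5 .
\]
The last claim is Lemma~\ref{lem:comparison}(b).
\end{proof}

\subsection{Termination}

\begin{lemma}\label{lem:termination}
Let $(\bx,\lambda)$ be centered. If $\lambda\norm{\bx}_1\ge2N/\eps$, then $f(\bx)\ge(1-\eps)\lambda\norm{\bx}_1$. This holds in particular if $\lambda-\rho\le\eps\rho/(4N)$.
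\end{lemma}

\begin{proof}
With $\bh$ as in Lemma~\ref{lem:direction},
\[
 f(\bx)+N-\lambda\norm{\bx}_1=\ip{\one}{\br_\lambda(\bx)}=\ip{\one}{\bH\bh}=\ip{\one}{\bh}\ge-N .
\]
So $f(\bx)\ge\lambda\norm{\bx}_1-2N$, which proves the first claim. Lemma~\ref{lem:comparison}(a), applied to $\xs{\lambda}$, gives $\norm{\xs{\lambda}}_\infty\ge1/(\lambda-\rho)$. Hence $\norm{\bx}_1\ge1/(2(\lambda-\rho))$, and the second claim follows.
\end{proof}

\section{Newton steps using Laplacian solvers}\label{sec:newton}

Lemma~\ref{lem:comparison}(b) says that the exact Newton step never overshoots the path. We now show that it does not fall far short either, provided its entries are below a constant. The lemma does not assume $\lambda>\rho$. It proves this, which is why the algorithm can lower $\lambda$ safely without knowing $\rho$.

\begin{lemma}\label{lem:sandwich}
Let $(\bx,\lambda)$ be subcentral, and suppose that $\bh=\bH(\bx)^{-1}\br_\lambda(\bx)\le1/6$. Then $\lambda>\rho$ and
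\[
 \bh\le\log(\xs{\lambda}/\bx)\le\bh+0.044\cdot\one .
\]
\end{lemma}

\begin{proof}
Write $\bH=\bH(\bx)$ and $\br=\br_\lambda(\bx)$, and let $\bb$ witness subcentrality. We construct a point with non-positive residual. If $\bb$ were zero, $\bx\circ(\one+\frac54\bh)$ would be such a point. In general we need a small correction.

Define the linear map $\bB\by=\bH^{-1}(\bb\circ\by)$. By Lemma~\ref{lem:hessian}(b), for all $\by$ and $\by'$,
\[
 \ip{\bB\by}{\bH\by'}=\ip{\bb}{\by\circ\by'}\le2\eta\norm{\by}_{\bH}\norm{\by'}_{\bH}.
\]
So $\bB$ has operator norm at most $2\eta<1$ with respect to $\norm{\cdot}_{\bH}$. The equation
\[
 \bz=\bB\bigl(\bz+\tfrac54\bh-\tfrac14\one\bigr)
\]
therefore has a solution. Using Lemma~\ref{lem:direction} and $\norm{\one}_{\bH}=\sqrt N$, this solution satisfies
\[
 \norm{\bz}_\infty\le\norm{\bz}_{\bH}\le\frac{2\eta}{1-2\eta}\Bigl(\frac54\cdot\frac{\sqrt N}5+\frac{\sqrt N}4\Bigr)=\frac{\eta\sqrt N}{1-2\eta}\le0.002 .
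\]
Let $\bv=\frac54\bh+\bz$. Since $-\eta\le\bh\le1/6$, we have $-1<\bv\le1/4$. By construction,
\[
 \bH\bv=\tfrac54\br+\bb\circ(\bv-\tfrac14\one)=\tfrac54(\br-\bb)+(\one+\bv)\circ\bb .
\]
Substituting this into \eqref{eq:upper},
\[
 \br_\lambda(\bx\circ(\one+\bv))\le(\one+\bv)\circ\br-\bH\bv=(\bv-\tfrac14\one)\circ(\br-\bb)\le0 .
\]
By Lemma~\ref{lem:comparison}(a), $\lambda>\rho$ and
\[
 \log(\xs{\lambda}/\bx)\le\log(\one+\bv)\le\bv=\bh+\tfrac14\bh+\bz\le\bh+\bigl(\tfrac1{24}+0.002\bigr)\one .
\]
The lower bound is Lemma~\ref{lem:comparison}(b).
\end{proof}

Next we allow the step to be inexact. The error from earlier steps does not accumulate, because the new witness depends only on the error of the latest solve.

\begin{lemma}\label{lem:newton}
In the setting of Lemma~\ref{lem:sandwich}, let $\bH=\bH(\bx)$ and suppose that $\norm{\tbh-\bh}_{\bH}\le\delta\norm{\bh}_{\bH}$. Let $\bx_+=\bx\circ e^{\tbh}$. Then $\norm{\tbh}_\infty\le1/5$, the pair $(\bx_+,\lambda)$ is centered, and
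\begin{equation}\label{eq:witness}
 \br_\lambda(\bx_+)\ge\bb_+:=e^{\tbh}\circ\bH(\bh-\tbh).
\end{equation}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:direction}, $\norm{\tbh-\bh}_{\bH}\le\delta\sqrt N/5\le0.001$. Hence $\norm{\tbh}_\infty\le1/5$ and $\norm{\tbh}_{\bH}\le\sqrt N/4$. Lemma~\ref{lem:sandwich} gives $\lambda>\rho$ and
\[
 \log(\xs{\lambda}/\bx_+)=\log(\xs{\lambda}/\bx)-\tbh\le0.044+0.001\le1/20 .
\]
Inequality \eqref{eq:witness} is \eqref{eq:lower} with $\bv=\tbh$. It remains to bound $\bb_+$ in the dual norm of $\bH_+=\bH(\bx_+)$. By Lemma~\ref{lem:hessian}(c), $\norm{e^{\tbh}}_{\bH}\le1.3\sqrt N$, and $\norm{\by}_{\bH}\le e^{1/10}\norm{\by}_{\bH_+}$ for every $\by$. So by Cauchy--Schwarz and Lemma~\ref{lem:hessian}(b),
\begin{align*}
 \ip{\bb_+}{\by}=\ip{e^{\tbh}\circ\by}{\bH(\bh-\tbh)}
 &\le2\,\norm{e^{\tbh}}_{\bH}\,\norm{\by}_{\bH}\,\norm{\bh-\tbh}_{\bH}\\
 &\le2\cdot1.3\sqrt N\cdot e^{1/10}\norm{\by}_{\bH_+}\cdot\frac{\delta\sqrt N}5\le\delta N\norm{\by}_{\bH_+}.
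\end{align*}
Thus $\norm{\bb_+}_{\bH_+^{-1}}\le\delta N=\eta$.
\end{proof}

\subsection{The algorithm}

\begin{lemma}\label{lem:iteration}
If an iteration of Algorithm~\ref{alg:ipm} starts from a centered pair $(\bx,\lambda)$, then it ends with a centered pair $(\bx_+,\lambda')$ satisfying $\lambda'<\lambda$, $\bx_+\le e^{1/5}\bx$, and
\[
 \lambda'-\rho\le\Bigl(1-\frac1{50\log(2N)}\Bigr)(\lambda-\rho).
\]
\end{lemma}

\begin{proof}
Let $\bH=\bH(\bx)$ and $\bxi=\bH^{-1}\bx$. By Lemma~\ref{lem:hessian}(a), $\bxi\ge0$ and
\[
 \norm{\tbxi-\bxi}_\infty\le\delta\norm{\bxi}_{\bH}\le\delta\sqrt N\norm{\bxi}_\infty\le10^{-3}\norm{\bxi}_\infty .
\]
Therefore $0.099\le(\lambda-\lambda')\norm{\bxi}_\infty\le0.101$.

Since $\br_{\lambda'}(\bx)=\br_\lambda(\bx)+(\lambda-\lambda')\bx\ge\br_\lambda(\bx)$, the pair $(\bx,\lambda')$ is subcentral. Its Newton direction is
\[
 \bh'=\bh+(\lambda-\lambda')\bxi,\qquad\text{where }\bh=\bH^{-1}\br_\lambda(\bx).
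\]
Lemma~\ref{lem:direction} gives $-\eta\le\bh\le1/20$, so $\bh'\le0.151\le1/6$. By Lemma~\ref{lem:newton}, the pair $(\bx_+,\lambda')$ is centered and $\bx_+\le e^{1/5}\bx$.

To measure progress, choose $i$ maximizing $\bxi(i)$. Then $\bh'(i)\ge0.098$. By Lemma~\ref{lem:comparison}(b) and the centeredness of $(\bx,\lambda)$,
\[
 \log\frac{\xs{\lambda'}(i)}{\xs{\lambda}(i)}=\log\frac{\xs{\lambda'}(i)}{\bx(i)}-\log\frac{\xs{\lambda}(i)}{\bx(i)}\ge0.098-0.05>\frac1{25}.
\]
Write $\lambda'=\lambda-t(\lambda-\rho)$. Either $t>1/2$, or Theorem~\ref{thm:stability} gives $2t\log(2N)\ge1/25$. In both cases $t\ge1/(50\log(2N))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ipm}]
By Lemmas~\ref{lem:init} and~\ref{lem:iteration}, every iterate is centered, and after $T$ iterations
\[
 \lambda-\rho\le25N\rho\,\exp\Bigl(-\frac T{50\log(2N)}\Bigr).
\]
For the stated number of iterations this is at most $\eps\rho/(4N)$, so the loop has ended by Lemma~\ref{lem:termination}. The output guarantee follows from the stopping rule and $\lambda>\rho$.
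\end{proof}

For matrices, $\bH(\bx)$ is already a sparse grounded Laplacian. In general a term of $f$ with many variables contributes a clique to $\bL$, which we replace by a star.

\begin{lemma}\label{lem:hsolve}
$\textsc{HSolve}(\bx,\bc,\delta)$ can be implemented with $O(s)$ operations and one solve, to accuracy $\delta$, in a grounded Laplacian with $O(s)$ non-zero entries.
\end{lemma}

\begin{proof}
Let $\bM$ be the matrix of the following quadratic form in $(\bv,\by)\in\R^N\times\R^K$:
\[
 \sum_i\bv(i)^2+\sum_k\phi_k(\bx)\sum_i\bw_k(i)\bigl(\bv(i)-\by(k)\bigr)^2 .
\]
It is a grounded Laplacian with $O(s)$ non-zero entries. For fixed $\bv$, the form is minimized by $\by(k)=\ip{\bw_k}{\bv}$, and the minimum is $\bv^\top\bH\bv$. So $\bH$ is a Schur complement of $\bM$. The solution of $\bM(\bv,\by)=(\bc,0)$ thus has $\bv=\bH^{-1}\bc$ and $\norm{(\bv,\by)}_{\bM}=\norm{\bv}_{\bH}$. If $(\tbv,\widetilde{\by})$ solves this system to accuracy $\delta$, then
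\[
 \norm{\tbv-\bv}_{\bH}\le\norm{(\tbv-\bv,\widetilde{\by}-\by)}_{\bM}\le\delta\norm{\bv}_{\bH}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:tensor}]
Construct $f$ by Lemma~\ref{lem:reduction}, run Algorithm~\ref{alg:ipm}, and convert its output by Lemma~\ref{lem:reduction}. As $N=O(s)$, Theorem~\ref{thm:ipm} gives the accuracy guarantee and the bound of $O(\log s\cdot\log\frac s\eps)$ iterations. Computing $f$, $\br_\lambda$ and the updates takes $O(s)$ operations. Since $\delta=10^{-3}N^{-3/2}$, each solve takes expected time $\Ot(s)$ by Lemma~\ref{lem:hsolve} and Theorem~\ref{thm:solver}. This proves Theorem~\ref{thm:tensor}.

For Theorem~\ref{thm:main}, take $P(\bv,\bu)=\bv^\top\bA\bu$ with exponents $q^*$ and $p$. By duality $\norm{P}=\norm{\bA}_{p\to q}$, and $\norm{\bA\bu}_q\ge\bv^\top\bA\bu$ whenever $\norm{\bv}_{q^*}=1$.
\end{proof}

\subsection{A dual certificate}

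By \eqref{eq:dual}, any $\bx'>0$ with $\nabla f(\bx')\le\lambda$ proves that $\rho\le\lambda$, and this can be verified in linear time. For a matrix with $1<p=q<\infty$, such a point is a pair of weights for the Schur test: in the variables of Lemma~\ref{lem:reduction}, the condition reads $\bA\bu\le\lambda\bv^{p^*-1}$ and $\bA^\top\bv\le\lambda\bu^{p-1}$, where $\bv=(p^*\bx'_1)^{1/p^*}$ and $\bu=(p\bx'_2)^{1/p}$.

\begin{proposition}\label{prop:certificate}
Given the output $(\bx,\lambda)$ of Algorithm~\ref{alg:ipm}, one can compute $\bx'>0$ with $\nabla f(\bx')\le\lambda$ in expected time $\Ot(s\log\frac1\eps)$.
\end{proposition}

\begin{proof}
We make two solves to accuracy $\eps\delta$. Set
\[
 \tbh_1=\textsc{HSolve}(\bx,\br_\lambda(\bx),\eps\delta),\quad
 \by=\bx\circ e^{\tbh_1},\quad
 \tbh_2=\textsc{HSolve}(\by,\br_\lambda(\by),\eps\delta),\quad
 \bx'=\by\circ(\one+2\tbh_2).
\]
By Lemmas~\ref{lem:direction} and~\ref{lem:newton}, $(\by,\lambda)$ is centered and $\norm{\tbh_1}_\infty,\norm{\tbh_2}_\infty\le1/5$.

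Either $\bx$ is the initial point, or the previous iterate failed the stopping test. In both cases $\lambda\norm{\bx}_1\le2e^{1/5}N/\eps$, by Lemmas~\ref{lem:termination} and~\ref{lem:iteration}. So $f(\bx)$ and $f(\by)$ are at most $3N/\eps$, and $\bH\preceq(4N/\eps)\bI$ at both points. Each of the two solves therefore satisfies
\[
 \norm{\br_\lambda-\bH\tbh}_\infty\le\sqrt{4N/\eps}\cdot\eps\delta\cdot\sqrt N/5\le0.001 .
\]
Now \eqref{eq:witness} gives $\br_\lambda(\by)\ge-0.002$, and \eqref{eq:upper} gives
\[
 \br_\lambda(\bx')\le-(\one-2\tbh_2)\circ\br_\lambda(\by)+2\bigl(\br_\lambda(\by)-\bH(\by)\tbh_2\bigr)\le1.4\cdot0.002+0.002<1 .
\]
This says that $\bg(\bx')\le\lambda\bx'$.
\end{proof}

\section{Limits to further improvement}\label{sec:limits}

\subsection{The dependence on the accuracy}

Theorem~\ref{thm:main} reduces the norm problem to Laplacian solving. There is a simple reduction in the other direction, already for $p=q=2$.

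\begin{proposition}\label{prop:reverse}
Let $\bM$ be a grounded Laplacian with $\kappa^{-1}\bI\preceq\bM\preceq\bI$, let $\bc\ge0$ be a Euclidean unit vector, and let $0<\gamma<1$. Put $\sigma=\gamma/(4\kappa)$ and $\eps=\sigma^4/25$, and consider the non-negative matrix
\[
 \bA=\begin{pmatrix}\bI-\bM&\sigma\bc\\ \sigma\bc^\top&1\end{pmatrix}.
\]
If a unit vector $\bu=(\by,t)$ has $\norm{\bA\bu}_2\ge(1-\eps)\norm{\bA}_{2\to2}$, then $\norm{\by/(\sigma t)-\bM^{-1}\bc}_2\le\gamma\norm{\bM^{-1}\bc}_2$.
\end{proposition}

\begin{proof}
Write $a=\norm{\bA}_{2\to2}=1+\mu$, so that $0\le\mu\le\sigma\le1/4$. As $0\preceq a^2\bI-\bA^2\preceq a^2\bI$,
\[
 \norm{(a^2\bI-\bA^2)\bu}_2^2\le a^2\,\bu^\top(a^2\bI-\bA^2)\bu\le2\eps a^4 .
\]
Since $a\bI+\bA\succeq(1-\sigma)\bI\succeq\bI/2$, it follows that $\norm{(a\bI-\bA)\bu}_2\le5\sqrt\eps=\sigma^2$. The first block of this vector is $\bz=(\bM+\mu\bI)\by-\sigma t\bc$. Hence $\norm{\by}_2\le\kappa(\sigma+\sigma^2)\le1/2$, and so $|t|\ge1/2$. Finally,
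\[
 \frac{\by}{\sigma t}-\bM^{-1}\bc=(\bM+\mu\bI)^{-1}\Bigl(\frac{\bz}{\sigma t}-\mu\bM^{-1}\bc\Bigr).
\]
This has norm at most $\kappa\sigma(2+\norm{\bM^{-1}\bc}_2)$, and $\norm{\bM^{-1}\bc}_2\ge1$.
\end{proof}

A general right-hand side can be split into its positive and negative parts. So an algorithm that found near-maximizers at a cost of $\Ot(s)\cdot o(\log\frac1\eps)$ would solve grounded Laplacian systems at a cost of $\Ot(s)\cdot o(\log\frac\kappa\gamma)$. We know of no such solver.

\subsection{The range of exponents}

Theorem~\ref{thm:main} is uniform in $p$ and $q$. No polynomial bound of that kind can cover $p<q$, unless NP has randomized polynomial-time algorithms.

\begin{proposition}\label{prop:hard}
Given a matrix $\bA\in\{0,1\}^{n\times n}$, it is NP-hard to approximate $\norm{\bA}_{p\to q}$ to relative error $n^{-44}$, where $q=n^{40}$ and $p=q^*<q$.
\end{proposition}

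\begin{proof}
Assume $n\ge2$ and $\bA\ne0$. Let $\omega$ be the largest number of entries in an all-ones submatrix of $\bA$. Computing $\omega$ is the maximum edge biclique problem, which is NP-hard \cite{Pee03}. Let $a=\norm{\bA}_{p\to q}$. We show that $\omega\le a^q\le\omega+1/2$. An approximation of $a$ to relative error $n^{-44}$ then determines $\omega$.

Let $\tau=1/q$. Then $a$ is the maximum of $\sum_{i,j}\bA(i,j)\pi_{ij}^{1-\tau}$, where $\pi_{ij}=\bz(i)\by(j)$ for probability vectors $\bz$ and $\by$. Uniform distributions on the rows and columns of an all-ones submatrix give $a\ge\omega^\tau\ge1$.

Now fix a maximizer, and let $\sigma$ be the mass of $\pi$ on the zeros of $\bA$. H\"older's inequality gives $1\le a\le(1-\sigma)^{1-\tau}n^{2\tau}$, so $\sigma\le4\tau\log n<n^{-36}$. Therefore the rows with $\bz(i)\ge n^{-18}$ and the columns with $\by(j)\ge n^{-18}$ span an all-ones submatrix. Put $c_{ij}=1$ on this submatrix and $c_{ij}=1/(4n^2)$ elsewhere. Outside the submatrix, $\pi_{ij}^{1-\tau}\le n^{-9}$ and $1-c_{ij}^\tau\le\tau\log(4n^2)\le2n\tau$. Using H\"older's inequality again,
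\[
 a\le\sum_{i,j}\pi_{ij}^{1-\tau}c_{ij}^\tau+2\tau n^{-6}\le(\omega+\tfrac14)^\tau+\frac{\tau}{8n^2}\le(\omega+\tfrac12)^\tau .
\]
The last step is the mean value theorem, together with $\omega+\frac12\le2n^2$.
\end{proof}

Proposition~\ref{prop:hard} uses exponents that grow with $n$, and we do not settle the complexity for fixed $1<p<q<\infty$. We also do not know whether the factor $\log N$ in Theorem~\ref{thm:ipm} can be removed, which would leave $O(\log(N/\eps))$ solves.

\section*{AI Methodology}

The results and the text of this paper were produced by an AI model, Claude. The algorithm has not been implemented, and the proofs have not been machine-checked.

\begin{thebibliography}{KOSZ13}

\bibitem[AJSS19]{AJSS19}
A.~Ahmadinejad, A.~Jambulapati, A.~Saberi and A.~Sidford.
Perron--Frobenius theory in nearly linear time: positive eigenvectors, M-matrices, graph kernels, and other applications.
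In \emph{SODA}, 2019. arXiv:1810.02348.

\bibitem[Boy74]{Boy74}
D.~W. Boyd. The power method for $\ell^p$ norms. \emph{Linear Algebra Appl.}, 9, 1974.

\bibitem[BV11]{BV11}
A.~Bhaskara and A.~Vijayaraghavan. Approximating matrix $p$-norms. In \emph{SODA}, 2011.

\bibitem[EKL10]{EKL10}
J.~Esparza, S.~Kiefer and M.~Luttenberger. Computing the least fixed point of positive polynomial systems. \emph{SIAM J. Comput.}, 39, 2010.

\bibitem[ER09]{ER09}
M.~Englert and H.~R\"acke. Oblivious routing for the $L_p$-norm. In \emph{FOCS}, 2009.

\bibitem[FG23]{FG23}
S.~Friedland and S.~Gaubert. Complexity of geometric programming in the Turing model and application to nonnegative tensors. arXiv:2301.10637.

\bibitem[GHT20]{GHT20}
A.~Gautier, M.~Hein and F.~Tudisco. Computing the norm of nonnegative matrices and the log-Sobolev constant of Markov chains. arXiv:2002.02447.

\bibitem[GTH19]{GTH19}
A.~Gautier, F.~Tudisco and M.~Hein. A unifying Perron--Frobenius theorem for nonnegative tensors via multi-homogeneous maps. \emph{SIAM J. Matrix Anal. Appl.}, 40, 2019. arXiv:1801.04215.

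\bibitem[JLSW20]{JLSW20}
H.~Jiang, Y.~T. Lee, Z.~Song and S.~C. Wong. An improved cutting plane method for convex optimization, convex-concave games, and its applications. In \emph{STOC}, 2020.

\bibitem[Kin61]{Kin61}
J.~F.~C. Kingman. A convexity property of positive matrices. \emph{Quart. J. Math.}, 12, 1961.

\bibitem[KOSZ13]{KOSZ13}
J.~A. Kelner, L.~Orecchia, A.~Sidford and Z.~A. Zhu. A simple, combinatorial algorithm for solving SDD systems in nearly-linear time. In \emph{STOC}, 2013.

\bibitem[KS16]{KS16}
R.~Kyng and S.~Sachdeva. Approximate Gaussian elimination for Laplacians: fast, sparse, and simple. In \emph{FOCS}, 2016.

\bibitem[LST26]{LST26}
C.-H. Liu, A.~Sidford and T.-W. Tu. Near-optimal parallel $M$-matrix scaling. arXiv:2610.22302, 2026.

\bibitem[OR70]{OR70}
J.~M. Ortega and W.~C. Rheinboldt. \emph{Iterative Solution of Nonlinear Equations in Several Variables}. Academic Press, 1970.

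\bibitem[OV26]{OV26}
\'E.~Objois and A.~Vladu. Approximating $q\to p$ norms of non-negative matrices in nearly-linear time. 2026. Preprint at arXiv:2503.19553.

\bibitem[Pee03]{Pee03}
R.~Peeters. The maximum edge biclique problem is NP-complete. \emph{Discrete Appl. Math.}, 131, 2003.

\bibitem[Per20]{Per20}
F.~Permenter. A geodesic interior-point method for linear optimization over symmetric cones. arXiv:2008.08047. See also arXiv:2212.02294.

\bibitem[PS26]{PS26}
M.~Pirazzini and D.~A. Spielman. A fast and accurate algorithm for the $p\to q$ norm of sparse non-negative matrices. arXiv:2611.09601, 2026.

\bibitem[ST04]{ST04}
D.~A. Spielman and S.-H. Teng. Nearly-linear time algorithms for graph partitioning, graph sparsification, and solving linear systems. In \emph{STOC}, 2004.

\bibitem[Ste05]{Ste05}
D.~Steinberg. \emph{Computation of Matrix Norms with Applications to Robust Optimization}. Master's thesis, Technion, 2005.

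\bibitem[SZ23]{SZ23}
S.~Sachdeva and Y.~Zhao. A simple and efficient parallel Laplacian solver. arXiv:2304.14345, 2023.

\bibitem[Vla25]{Vla25}
A.~Vladu. Breaking the barrier of self-concordant barriers: faster interior point methods for M-matrices. In \emph{STOC}, 2025. arXiv:2504.20619.

\bibitem[VY96]{VY96}
S.~A. Vavasis and Y.~Ye. A primal-dual interior point method whose running time depends only on the constraint matrix. \emph{Math. Program.}, 74, 1996.

\bibitem[XBL25]{XBL25}
J.~Xu, X.~Bai and D.-H. Li. A variational characterization and a line search Newton--Noda method for the unifying spectral problem of nonnegative tensors. arXiv:2512.20031, 2025.

\end{thebibliography}

\end{document}
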